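# Infinite-time blow-up of the particle density for the Vlasov–Navier–Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a global strong solution of the unforced incompressible Vlasov–Navier–Stokes system in $\mathbb R^3$ whose particle density grows almost exponentially and whose velocity gradient does not tend to zero. The initial velocity is smooth, the initial distribution is continuous and compactly supported, and the mass and energy are arbitrarily small. The uniform density bound of the small-data theory is therefore false in general, and solutions need never enter the small-data regime.

## 1. Introduction

Consider, for $x,v\in\mathbb R^3$,
$$
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v((u-v)f)=0,\qquad
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\Pi=\int(v-u)f\,dv,\qquad \operatorname{div}u=0. \tag{VNS}
$$
Write $\rho=\int f\,dv$ and $E_0=\frac12\|u\|_2^2+\frac12\iint|v|^2f$. Global Leray solutions exist [BDGM, HMMM]. When $f=0$, Leray's solutions eventually become small and regular, so the small-data theory describes their long-time behaviour. The basic question is whether this remains true with particles. It depends on bounding $\rho$ uniformly in time.

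**Previous results.**

- Choi and Kwon [CK] proved relaxation on the torus assuming $\rho\in L^\infty_tL^{3/2}_x$. Han-Kwan [HK] proved energy decay in $\mathbb R^3$ assuming $\rho\in L^\infty_{t,x}$.
- For small data, the bounds $\rho\in L^\infty_{t,x}$ and $\int_1^\infty\|\nabla u\|_\infty\,dt<\infty$ were proved by Han-Kwan, Moussa and Moyano [HMM] on the torus and by Han-Kwan [HK] in $\mathbb R^3$.
- Danchin [D] reached Fujita–Kato regularity and the optimal rate $E_0\lesssim t^{-3/2}$, for $u_0$ in $L^1$ or in $\dot B^{-3/2}_{2,\infty}$. Han-Kwan, Miot, Moussa and Moyano [HMMM] extended global well-posedness to critical Besov spaces. In all these works the smallness threshold depends on a pointwise norm of $f_0$.
- For large data, Danchin and Shou [DS] obtained algebraic relaxation on $\mathbb T^2$. Li [Li] proved a Leray structure theorem on bounded time intervals on $\mathbb T^3$.

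To my knowledge, it was not known whether the density of a regular solution can be unbounded as $t\to\infty$. We show that it can.

**Theorem 1.** *There are constants $C,c>0$ with the following property. For every $\varepsilon>0$ there exist a divergence-free $u_0\in H^\infty$ and a nonnegative $f_0\in C_c(\mathbb R^6)$, supported in $\{|x|+|v|\le\varepsilon\}$, with*
$$\|u_0\|_{H^1}+\|f_0\|_{L^1}\le\varepsilon,\qquad \|u_0\|_{\dot B^{-3/2}_{2,\infty}}\le C,$$
*for which (VNS) has a global strong solution, $u\in L^\infty_{\rm loc}([0,\infty);W^{1,\infty})$, satisfying:*

1. *$E_0(t)+\|u(t)\|_\infty\le C(1+t)^{-3/2}$, and $|v-u(t,x)|\le C(1+t)^{-5/2}$ on the support of $f(t)$.*
2. *For each $k\in(3,\infty]$ and all sufficiently large $t$,*
$$\|\rho(t)\|_{L^k}\ge\exp\big(t/\log^{10}t\big).$$
*Moreover $\rho(t)$ converges weakly in $L^2$ to a function that lies in no $L^k$ with $k>3$.*
3. *$\limsup_{t\to\infty}\|\nabla u(t)\|_\infty\ge c$.*

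By the weak–strong uniqueness theorem of [HMMM], a Leray solution with such data and with $u\in L^\infty_{\rm loc}W^{1,\infty}$ is the only Leray solution. The growth is nearly the fastest possible, since bounded velocities and $\|f(t)\|_\infty=e^{3t}\|f_0\|_\infty$ give $\|\rho(t)\|_\infty\lesssim e^{3t}$.

The theorem also shows that the dependence of Danchin's threshold on pointwise norms of $f_0$ cannot be removed in the $\dot B^{-3/2}_{2,\infty}$ setting. It does not decide whether $E_0(t)\to0$ for all data. Our $f_0$ is not claimed to be smooth, and our $u_0$ is not in $L^1$.

**Mechanism.** A decelerating background flow makes all particles slip through the fluid at speed $g\sim t^{-5/2}$. A cloud, or *body*, of size $R$ and mass $\mu R^2$ then creates a velocity gradient of size $\mu g$, however small $R$ is.

We nest many bodies. The larger ones deform each smaller one from a pancake into a needle, and it acts mainly while it is round. Together they produce, at a late time, a burst of strain that acts as a lens. The lens compresses a dilute cloud by a factor $\kappa$ in two directions, and that cloud becomes the next generation of bodies. The gain $\kappa^{-2}$ exceeds the density this generation needs, so the process repeats forever from bounded data.

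Nested layers driven by the strain of larger ones follow Córdoba and Martínez-Zoroa [CM]. Summing weak strains over many scales goes back to [BL, E], and the idea of a self-replicating machine to Tao [T]. Focusing of inertial particles is known in physics [WM]. The Lagrangian stability estimates are of the kind used in sedimentation [H].

## 2. Preliminaries

Time starts at a large $T_0$, and we translate it at the end. Write $x=(x',x_3)$. *Symmetric* means invariant under rotations and reflections of the first two coordinates. A positive function $h$ is *almost decreasing* if $h(t)\le2h(s)$ for $s\le t$.

### 2.1 Kernels

The kernel $\mathcal O(s)$ of $e^{s\Delta}\mathbb P$ satisfies $|\nabla^k\mathcal O(s,x)|\le C_k(\sqrt s+|x|)^{-3-k}$. Set
$$\mathcal L\Psi(t)=\int_{T_0}^t\mathcal O(t-s)*\Psi(s)\,ds,\qquad \Phi(x)=\int_0^\infty\mathcal O(s,x)e_3\,ds=\frac1{8\pi}\Big(\frac{e_3}{|x|}+\frac{x_3x}{|x|^3}\Big).$$
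For a density $\rho$ put $[\rho]=\int_0^\infty s^{-3}\sup_x\rho(B_s(x))\,ds$. The layer-cake formula and Hölder's inequality give
$$
\begin{gathered}
\sup_x\int\frac{\rho(dy)}{|x-y|^2}+\int_0^\infty\sup_x\int\frac{\rho(dy)}{(\sqrt s+|x-y|)^4}\,ds\le C[\rho]\le C\|\rho\|_\infty^{2/3}\|\rho\|_1^{1/3},\\
\int_0^\infty\big\||\mathcal O(s)|*\rho\big\|_\infty ds\le C\|\rho\|_2^{2/3}\|\rho\|_1^{1/3}.
\end{gathered}\tag{2.1}
$$
Suppose $\rho,\tilde\rho$ are images of one measure under maps differing by at most $d\le1$. Splitting the kernels at distance $4d$ gives
$$\|\Phi*(\rho-\tilde\rho)\|_\infty\le Cd([\rho]+[\tilde\rho]),\qquad \|\nabla\Phi*(\rho-\tilde\rho)\|_\infty\le Cd^{1/2}\|\rho+\tilde\rho\|_{L^1\cap L^\infty}.\tag{2.2}$$

### 2.2 The background flow

Let
$$w(t)=\mathbb P\big((4\pi t)^{-3/2}e^{-|x|^2/4t}e_3\big),\qquad g_0(t)=(4\pi)^{-3/2}t^{-5/2},$$
so that $\partial_tw(t,0)=-g_0e_3$. We always take $u(T_0)=w(T_0)$ and a symmetric $f_0\in C_c$ supported in
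$$\mathcal D=\{|x|+|v-v_*|\le T_0^{-3}\},\qquad v_*=w(T_0,0)+g_0(T_0)e_3 .$$
The system becomes
$$\ddot X+\dot X=u(t,X),\qquad u=w+\mathcal L\big(\mathcal F-\operatorname{div}(u\otimes u)\big),\qquad\mathcal F=\int(v-u)f\,dv.$$
The usual Picard iteration gives a unique local strong solution, which is symmetric. It continues as long as $\|u\|_{L^2\cap L^\infty}$ is bounded. Indeed, $\mathcal F$ is then bounded and compactly supported on bounded time intervals, so $u$ is bounded there in $C^{1,0.9}$. We call $\dot X-u(t,X)$ the *slip*.

**Lemma 2.** *Suppose $\|\rho\|_{L^1\cap L^2}\le T_0^{-1}$ on $[T_0,t^*)$. On this interval the following hold, with $o(1)\to0$ as $T_0\to\infty$.*

*(a) $\|u\|_\infty\le t^{-3/2}$ and $\|u\|_2\le t^{-3/4}$. Every trajectory starting in $\mathcal D$ has slip $g_0(t)(e_3+o(1))$, and the slip has $C^{1/5}$ norm at most $Ct^{-2}$ near time $t$.*

*(b) $\int\|\nabla u\|_\infty\le CT_0^{-1}+C\int g_0[\rho]$ and $\int\|\nabla u\|_{C^{0.9}}\le C(1+\sup_t\|\rho\|_\infty)$.*

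*(c) If such a trajectory stays at distance at least $d\in(0,1]$ from $\operatorname{supp}\rho$ after time $s-1$, then*
$$\int_s^{t^*}\|\nabla u\|_{C^{1,1/2}(B_{d/4}(X))}\le C\big(d^{-C}+\sup_t\|\rho\|_\infty\big).$$

*Proof.* (a) We argue by continuity, assuming the bounds on $u$ and that all slips are at most $2g_0$. Then $\|\mathcal F\|_{L^1\cap L^2}\le CT_0^{-1}t^{-5/2}$. The $L^1$, $L^2$ and $L^\infty$ norms of $u\otimes u$ are at most $t^{-3/2}$, $t^{-9/4}$ and $t^{-3}$.

With a smooth cutoff, split $u-w=u_{\rm near}+u_{\rm far}$ into time lags $t-s\le2$ and $t-s\ge1$. Apply Young's inequality, using the $L^1$ norm of $u\otimes u$ for $s\le t/2$ and the other norms for $s\ge t/2$. This gives
$$\|u-w\|_\infty=o(t^{-3/2}),\qquad\|u-w\|_2=o(t^{-3/4}),$$
$$\|u_{\rm near}\|_{C^{1/5}_{t,x}}+\|\partial_tu_{\rm far}\|_\infty=o(t^{-5/2}),\qquad\|\nabla u_{\rm far}\|_\infty\le Ct^{-2}.$$
Also $|\dot X|\le Ct^{-3/2}$ and $|X|\le1$. Hence $z=\dot X-(w+u_{\rm far})(t,X)$ satisfies $\dot z+z=g_0(e_3+o(1))$, with $z(T_0)=g_0(T_0)(e_3+o(1))$. This proves (a) and improves the assumed bounds.

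(b) Bound $\mathcal L\mathcal F$ by (2.1) and the kernel estimates. For the nonlinear term use $\|\nabla\mathcal O(s)\|_1\le Cs^{-1/2}$ when $s\le1$, with $s^{-0.95}$ for the Hölder norm, and $\|\nabla\mathcal O(s)\|_2\le Cs^{-5/4}$ when $s\ge1$. That term is absorbed because $\|u\|_{L^2\cap L^\infty}$ is small.

(c) Speeds are at most $1$, so the source $\mathcal F$ is at parabolic distance at least $d/2$ from the ball. For the nonlinear term, use (b), the bound $\|u\cdot\nabla u\|_{C^{0.9}}\le C\|u\|_\infty\|\nabla u\|_{C^{0.9}}$, and the smoothing estimate $Cs^{-0.8}$ for $\nabla\mathcal O(s):C^{0.9}\to C^{1,1/2}$ when $s\le1$. ∎

### 2.3 Linearized motion

The difference $\xi$ of two trajectories solves $\ddot\xi+\dot\xi=B\xi$, where $B$ is the average of the gradient of the field over the segment joining them. We often use Gronwall's inequality in the form
$$\ddot\xi+\dot\xi=B\xi+h\quad\Longrightarrow\quad|(\xi,\dot\xi)(t)|\le Ce^{C\int_s^t|B|}\Big(|(\xi,\dot\xi)(s)|+\int_s^t|h|\Big).\tag{2.3}$$

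**Lemma 3.** *Let $F=\operatorname{diag}(F_i)>0$ solve $\ddot F+\dot F=AF$ on $[t_1,t_2)$. Put $M=\dot FF^{-1}$ and assume that*
$$G_i(t)=\int_t^{t_2}e^{t-s}\frac{F_i(t)^2}{F_i(s)^2}\,ds<\infty,\qquad \eta=\sum_{i,j}\int_{t_1}^{t_2}\sqrt{G_iG_j}\,|B_{ij}-A_{ij}|\le\frac15 .$$
*Then there is a matrix $E(t)$ with $E(t_1)=0$, $\int|E|\le2\eta$ and $\sqrt{G_iG_j}|E_{ij}|\le\eta$, with the following property. If $\ddot\xi+\dot\xi=B\xi$, then $\psi=\dot\xi-(M+E)\xi$ solves $\dot\psi=-(1+M+E)\psi$.*

*Proof.* Let $\tilde M=M+E$ solve $\dot{\tilde M}+\tilde M+\tilde M^2=B$, which yields the equation for $\psi$. Since $\dot G_i=(1+2M_{ii})G_i-1$, the quantities $n_{ij}=\sqrt{G_iG_j}E_{ij}$ satisfy
$$\dot n_{ij}+\tfrac12(G_i^{-1}+G_j^{-1})n_{ij}+\sum_kn_{ik}G_k^{-1}n_{kj}=\sqrt{G_iG_j}(B-A)_{ij}.$$
Put $n=\sum|n_{ij}|$ and $\mathcal N=\sum\frac12(G_i^{-1}+G_j^{-1})|n_{ij}|\ge|E|$. The quadratic terms total at most $2n\mathcal N$. Thus $n+\frac12\int\mathcal N\le\eta$ as long as $n\le\frac14$, hence on the whole interval. ∎

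A *strain* is a function $a\in L^1(T_0,\infty)$. It defines $A=\operatorname{diag}(-a,-a,2a)$, which is the form of the gradient of a symmetric divergence-free field on the axis. Let $F=\operatorname{diag}(p,p,q)$ solve $\ddot F+\dot F=AF$ with $F(T_0)=I$ and $\dot F(T_0)=0$. Then $F$ has a limit at infinity and $\dot F\to0$.

Fix a small absolute constant $\delta$, to be chosen in Section 3. Call $a$ *admissible* if $\int a_-\le\delta$ and $\inf p>0$. In that case let $G=G_1$, with $t_2=\infty$, and $r=G/p$. Denote by $\ell_p,\ell_q,\ell_r$ the logarithmic derivatives of $p,q,r$.

**Lemma 4.** *Let $a$ be admissible, $s\le t$, and $\mathcal A=\int_s^ta_+$.*

*(a) The functions $p,1/q,1/r$ are almost decreasing, and $p^2q$ is nonincreasing. Also $|\ell_p|,|\ell_q|,|\ell_r|\le3$, $\int_t^{t+1}|a|\le C$, $G\ge c$ and $G_3\asymp1$.*

*(b) $p(s)/p(t)\ge ce^{\mathcal A}$ and $ce^{\mathcal A/2}\le q(t)/q(s)\le Ce^{2\mathcal A}$.*

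*(c) If $|\ell_p|\le\frac1{10}$ on $[s,t]$, then $p(s)/p(t)\le Ce^{2\mathcal A}$. If $|\ell_q|,|\ell_r|\le\frac1{10}$ there, then $(r/q)(t)\le Ce^{-\mathcal A/2}(r/q)(s)$.*

*(d) Suppose $\int_t^{t+1}|a|\le\eta\le c$ for $t\in[s_1,s_2]$. On that interval:*

- *$|\ell_q|\le C\eta+Ce^{-(t-s_1)/2}$;*
- *$|\ell_p|\le C\eta$ once $t\ge s_1+(1+|\log p(\infty)|)/\eta$;*
- *$|\ell_r|\le C\eta$ if $s_2=\infty$.*

*Proof.* Direct computation gives
$$\dot\ell_p+\ell_p+\ell_p^2=-a,\quad\dot\ell_q+\ell_q+\ell_q^2=2a,\quad-\dot\ell_r+\ell_r-\ell_r^2=a,\quad\ell_r=1+\ell_p-1/G.\tag{2.4}$$
Apply Duhamel's formula forward to the first two equations, and backward from $\ell_r(\infty)=0$ to the third. It shows that $(\ell_p)_+,(\ell_q)_-,(\ell_r)_-$ are $O(\delta)$ in $L^1\cap L^\infty$, so in particular $q>0$. It also shows that $2\ell_p+\ell_q\le0$. The last identity then gives $\ell_p\ge-1-C\delta$ and $\ell_r\le1+C\delta$. Integrating (2.4) over $[s,t]$ completes (a)–(c).

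Part (d) follows from Duhamel's formula by continuity. For $\ell_p$, start at a time when $|\ell_p|\le\eta$. Such a time exists because $\int|\ell_p|\le1+|\log p(\infty)|$. ∎

## 3. A lens made of nested bodies

In this section $T$ is large, $o(1)$ refers to $T\to\infty$, and $K$ denotes $\exp(CT^{1/100})$ with varying $C$. We are given:

- a time $t_1\ge T_0$ with $T/\log^5T\le t_1\le T/4$;
- a continuous $g$ with $|g/g_0-1|\le\delta$;
- an admissible strain $a_0$ with
$$\int(a_0)_-+\int_{T/8}^\infty|a_0|\le\frac\delta2,\qquad\int|a_0|\le T^{1/100},\qquad p_0(\infty)\ge e^{-T/\log T}.\tag{3.1}$$

Put $P=p_0/p_0(\infty)$. By Lemma 4(c),(d), $P\le C$ on $[T/4,\infty)$.

Body $j$ has a symmetric profile $0\le\mu_j\chi_j\in C_c(\mathbb R^3)$ and a flow $Y_j(t,y)$, where $Y_j(t_1,\cdot)$ is a $C^1$ diffeomorphism. For $t\ge t_1$ the model is
$$
\begin{gathered}
\ddot Y_j+\dot Y_j=A_{j-1}Y_j+U_j(Y_j)-U_j(0),\qquad\dot Y_j(t_1)=M_0(t_1)Y_j(t_1),\\
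\varrho_j=(Y_j)_\#(\mu_j\chi_j),\qquad U_j=g\,\Phi*\varrho_j,\qquad A_j=A_{j-1}+\nabla U_j(0).
\end{gathered}\tag{3.2}
$$
All strains equal $a_0$ before $t_1$.

**Proposition 5.** *There are absolute constants $s_0,\delta$ such that, for large $T$, (3.2) has a solution with $J\le T^{1/9}$ bodies and the following properties.*

*(M1) The masses lie in $[K^{-1},K]$, $\|\varrho_j\|_\infty\le KP^{-2}$, and $\sum_j\int g[\varrho_j]\le T^{1/200}$.*

*(M2) On $\operatorname{supp}\chi_j$ we have $K^{-1}\le|Y_j|\le KP$, and on $\operatorname{supp}\chi_J$ we have $|Y_J'|\ge K^{-1}$. Each support is a union of at most $C$ pieces, on each of which*
$$K^{-1}|y-\tilde y|\le|Y_j(t,y)-Y_j(t,\tilde y)|\le KP|y-\tilde y|.$$

*(M3) There is a segment $\Sigma$ of the axis on which $|Y_J|\le KP$. For $y\in\Sigma$, the strain $a^y$ of $A_{J-1}+\nabla U_J(Y_J(t,y))$ satisfies*
$$\int(a^y-a_0)_-+\int_{T\log^4T/8}^\infty|a^y-a_0|\le\frac C{\log^2T},\qquad\int_T^{T+s_0}a^y\ge\frac12 .$$
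*Moreover $|p^y|\le Kp_0$ at all times, and $p^y\ge p_0/K$ on $[T_0,T]$. At one end of $\Sigma$, $p^y\ge p_0/K$ at all times. At the other end, $p^y(\infty)\le-p_0(\infty)/K$.*

Thus some point of the axis is perfectly focused, while none of the bodies is.

### 3.1 Inserting one weak body

Given an admissible strain and a time $\tau\ge t_1$, a hat denotes normalization at $\tau$, as in $\hat p=p/p(\tau)$. Define
$$b=\mu g\,\frac{\log(2+\hat p)}{\hat p\max(\hat p,\hat q)},\qquad\mathcal E=\int_{t_1}^\infty bG .$$
The *standard profile* $\chi$ is a fixed continuous probability density on $\{|y'|\le1,\ 1\le y_3\le2\}$ that is an average of uniform horizontal discs, centred on the axis, with radii in $[\frac12,1]$.

**Lemma 6.** *If $\mathcal E\le c$, then (3.2) has a solution for one additional body with profile $\mu\chi$ and $Y(\tau,y)=y$. It satisfies $g[\varrho]\le Cb$. The new strain is*
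$$\tilde a=a+\mu g\,\mathsf k+O(\mathcal Eb),\qquad\mathsf k\asymp\hat q/\max(\hat p,\hat q)^3,$$
*and $\tilde p/p$ and $\tilde q/q$ are $1+O(\mathcal E)$.*

*Proof.* Let $\mathcal U$ be the set of continuous symmetric fields $U$, with continuous spatial gradient, such that $U(t,0)=0$ and $\|\nabla U(t)\|_\infty\le Db(t)$. For $U\in\mathcal U$, solve $\ddot Y+\dot Y=AY+U(Y)$ with $\dot Y(t_1)=M(t_1)Y(t_1)$. By Lemma 3, differences of trajectories obey
$$\dot\xi=(M+E)\xi,\qquad\int|E|\le CD\mathcal E.\tag{3.3}$$
So $Y(t_1)\mapsto Y(\tau)$ is a diffeomorphism, and we may label particles by $y=Y(\tau)$.

The Jacobian of $Y(t,\cdot)$ is comparable to $\hat p^2\hat q$. By symmetry $Y'$ is a scalar multiple of $y'$, and the scalar is the azimuthal eigenvalue of $\nabla_yY$. Hence $Y'=(1+O(D\mathcal E))\hat py'$.

For $t\ge\tau$ the body lies in a cylinder of radius $C\hat p$, so
$$\varrho(B_s)\le C\mu\min\big(s^3/(\hat p^2\hat q),\,s/\hat q\big).$$
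For $t\le\tau$, integrate (3.3) backward. This gives $|\xi|\le C\hat p|y-\tilde y|$, and then $|\xi'/\hat p-(y-\tilde y)'|\le CD\mathcal E|y-\tilde y|$. Labels at equal height therefore satisfy $|\xi'|\ge\frac12\hat p|y-\tilde y|$, so
$$\varrho(B_s)\le C\mu\min\big(s^3/(\hat p^2\hat q),\,s^2/\hat p^2,\,1\big).$$
Here $\hat p/\hat q\le\hat p^3$ by Lemma 4(a). In both cases $g[\varrho]\le Cb$, with $C$ independent of $D$ when $D\mathcal E$ is small.

By (2.1), for a large absolute $D$ the map $U\mapsto g(\Phi*\varrho-\Phi*\varrho(0))$ preserves $\mathcal U$. By (2.2) it is continuous and compact for locally uniform convergence of $U$ and $\nabla U$. The Schauder–Tychonoff theorem gives a fixed point.

Between $\tau$ and $t$ we have $\hat p/\hat q\le C\max(1,\hat p(t)/\hat q(t))$. The third component of (3.3), applied to the pair $(y,0)$, then gives $|Y_3/\hat q-y_3|\le C\mathcal E(1+|y'|\hat p/\hat q)$. Thus $|Y-\hat Fy|\le C\mathcal E|\hat Fy|$ on the support. Replacing $Y$ by $\hat Fy$ changes $\nabla U(0)$ by at most $C\mathcal Eg\int|x|^{-2}\varrho\le C\mathcal Eb$.

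By the divergence theorem, a disc of unit mass and radius $s$ at height $h$ produces the strain $gh/(8\pi(s^2+h^2)^{3/2})$ at the origin. Averaging gives $\mathsf k$. The last claim is Lemma 3 with $B=\tilde A$. ∎

Since $G=G(\tau)\hat p\hat r$, Lemma 4 gives
$$\mathsf k\le Ce^{-|\int_\tau^ta_+|},\qquad bG\le C\mu gG(\tau)\times\begin{cases}\hat p^{-1/2},&t\le\tau,\\ \hat r/\hat q,&t\ge\tau.\end{cases}\tag{3.4}$$

### 3.2 Building an imperfect lens

Set
$$N=\lceil\log^2T\rceil,\qquad\alpha=T^{-1/10},\qquad L=(\log\log T)^2,\qquad\Gamma=e^{L^2},\qquad S=s_0^2,$$
where $s_0$ is large and $\delta\le1/s_0$. We insert standard bodies one at a time. The current strain is $a_0+a^++a^{\rm err}$, where $a^+=\sum\mu g\mathsf k\ge0$ and $\int|a^{\rm err}|\le C\sum\mathcal E^2$. We check as we go that
$$\#\{\text{bodies}\}\le\alpha^{-1}T^{o(1)},\qquad\mathcal E\le\alpha T^{o(1)}\text{ for each body}.\tag{3.5}$$
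These bounds give $\int|a^{\rm err}|\le T^{-1/20}$. They keep the strain admissible and keep $p/p_0$ and $q$ in $[K^{-1},K]$.

**Step 1: from time scale $T$ to time scale $s_0$.** Let $s$ run through the numbers $2^is_0$, from the largest with $Ns\le T/2$ down to $s_0$. Divide $[T-Ns,T+Ns]$ into cells of length $s$. While some cell has $\int_{\rm cell}a^+<1$, insert a body with $\tau$ at the centre of that cell and $\mu g(T)=\alpha/s$.

We show inductively that $a^+\le C/s_0$ on $[T/8,\infty)$, with $C$ independent of $s_0$. Given this bound, Lemma 4(d) makes $\ell_p,\ell_q,\ell_r=O(1/s_0)$ and $G\le2$ on $[T/4,\infty)$. Then (3.4) and Lemma 4(b),(c) give
$$bG+\mu g\mathsf k\le C\mu g\exp\Big(-\tfrac12\Big|\int_\tau^ta^+\Big|\Big).$$
On the chosen cell $\hat p,\hat q\asymp1$, so $\mathsf k\ge c$. Each cell therefore receives at most $C/\alpha$ bodies.

The first level adds at most $CN^2T^{-1}(T/t)^{5/2}$ to $a^+$, and its bodies have $\mathcal E\le C\alpha N(T/t_1)^{3/2}$. At each later level, the cells of the previous level bound the exponential above by $C\exp(-c\min(|t-\tau|/s,N))$. Hence $\mathcal E\le C\alpha$. That level adds at most $C/s$ to $a^+$ on $[T/8,\infty)$, and at most $T^{-10}(T/t)^{5/2}$ on $[2T,\infty)$.

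Summing over $s$ closes the induction and proves (3.5) for this step.

**Step 2: approaching focus.** Insert bodies with $\tau=T$ and $\mu g(T)=\alpha$ as long as $G(T)<\Gamma$. Each adds at least $c\alpha$ to $\int_T^{T+1}a^+$. By Lemma 4(a), there can be at most $C/\alpha$ of them, with $C$ independent of $s_0$.

By (3.4) they add at most $C(T/t)^{5/2}\exp(-c\min(|t-T|/s_0,N))$ to $a^+$. So $a^+\le C/s_0$ still holds for $t\ge T/8$ with $|t-T|\ge S$. Lemma 4(d) gives
$$\ell_p,\ell_q=O(1/s_0)\text{ on }[T/4,T-S],\qquad\ell_q,\ell_r=O(1/s_0)\text{ on }[T+2S,\infty).\tag{3.6}$$
For any $\tau\in[T,T+3S]$, (3.4) now yields
$$bG\le C_{s_0}\,\mu g\,G(\tau)\exp\big(-c\min(|t-T|/s_0,N)\big).\tag{3.7}$$
Thus $\mathcal E\le C_{s_0}\alpha\Gamma$, and the next insertion is possible whenever $G(T)<\Gamma$. The process must stop, and it stops with $\Gamma\le G(T)\le2\Gamma$. This proves (3.5). We also have
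$$\int_{T\log^4T/8}^\infty a^+\le CN^2\log^{-6}T\le C\log^{-2}T.\tag{3.8}$$

### 3.3 The shape of the last body

The last body must focus the axis more strongly than it focuses itself. We first compute its linear effect.

Take $\tau=T+3S$, $\mathcal I=[\tau-L,\tau+L]$ and $\sigma=\hat p/\hat q$. Write $y=(y',z)$. For a smooth compactly supported profile $\chi$ put $U^0=g\,\Phi*\hat F_\#(\mu\chi)$. The formula for $\Phi$ shows that the horizontal $2\times2$ block of $\nabla U^0(t,\hat Fy)$ is $-\frac{\mu g}{8\pi\hat q^2}\mathcal T_\sigma\chi(y)$, where
$$\mathcal T_\sigma\chi=-\nabla'\Big[\frac{z\,y'}{(\sigma^2|y'|^2+z^2)^{3/2}}*\chi\Big]=\nabla'\Big[\frac{y'}{(\sigma^2|y'|^2+z^2)^{1/2}}*\partial_z\chi\Big].$$
Put the derivatives on $\chi$, using the first form for large $\sigma$ and the second for small $\sigma$. This gives
$$\|\mathcal T_\sigma\chi\|_{C^1(|y'|\le3)}\le C_\chi\frac{\log(2+1/\sigma)}{1+\sigma^2}.\tag{3.9}$$
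Define
$$\mathcal B[\chi]=\int_{\mathcal I}\omega\,\mathcal T_\sigma\chi\,dt,\qquad\omega=\frac{gG}{g(\tau)G(\tau)\hat q^2}.$$
For symmetric $\chi$, this matrix is diagonal in the radial–azimuthal frame.

On $\mathcal I$ we have $G\ge e^{-CL}\Gamma$. The function $H(t)=e^{-t}G/p^2=\int_t^\infty e^{-s}p^{-2}ds$ has logarithmic derivative $-1/G$. Hence
$$H=(1+o(1))H(\tau),\qquad\omega=(1+O(\delta))e^{t-\tau}\sigma^2\qquad\text{on }\mathcal I.\tag{3.10}$$
By (2.4) and (3.6), $\dot\sigma/\sigma$ equals $-1+O(1/s_0)$ on $[\tau-S,\tau+L]$ and $O(1/s_0)$ on $[\tau-L,T-S]$. It is bounded in between. Consequently
$$c\le\int_{\mathcal I}\omega\le\int_{\mathcal I}\omega(1+\sigma+|\log\sigma|)\le C_{s_0}.\tag{3.11}$$
For fixed $\chi$, dominated convergence with (3.9) also shows that
$$\mathcal B[\chi]\to\mathcal B_\infty[\chi]:=\int_0^\infty\mathcal T_\sigma\chi\,d\sigma\quad\text{uniformly on }\{|y'|\le2\},\tag{3.12}$$
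as $s_0\to\infty$ with $T$ large in terms of $s_0$.

**Lemma 7.** *For a suitable absolute $s_0$, there are a smooth symmetric $\chi\ge0$, a number $\lambda\asymp1$, and axis points $y_\pm$ such that*
$$I-\lambda\mathcal B[\chi]\ge c\ \text{ on }\operatorname{supp}\chi\cup\{y_+\},\qquad I-\lambda\mathcal B[\chi](y_-)\le-c .$$
*The support lies in $\{c\le|y'|\le2\}$. The support, the points $y_\pm$ and the derivatives of $\chi$ are bounded independently of $T$.*

*Proof.* Fix smooth nonnegative bumps $\Lambda(z)$ and $\vartheta(y')$, with $\vartheta$ radial and supported in $1\le|y'|\le2$. The profile consists of two rings and a long thin tube.

*Two rings.* Since $\int_0^\infty(\sigma^2|y'|^2+z^2)^{-3/2}d\sigma=|y'|^{-1}z^{-2}$,
$$\mathcal B_\infty[\vartheta\Lambda]=h(z)\nabla^2\Psi(y'),\qquad h=-\mathrm{pv}\tfrac1z*\Lambda,\quad\Psi=|y'|*\vartheta .$$
The function $h$ tends to zero at infinity. It is positive to the left of $\operatorname{supp}\Lambda$ and negative to the right. Both $\Delta\Psi(0)=\int|y'|^{-1}\vartheta$ and $\Delta^2\Psi(0)=\int|y'|^{-3}\vartheta$ are positive. So there are $c_1,c_2>0$ such that
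$$\chi_{\rm ring}=\vartheta(y')\Lambda(z)+\vartheta(y'/\nu)\Lambda(z+z_0)$$
satisfies
$$\mathcal B_\infty[\chi_{\rm ring}]=c_1\big(h(z)+\nu h(z+z_0)\big)I+c_2\big(h(z)+\nu^{-1}h(z+z_0)\big)\big(|y'|^2I+2y'\otimes y'\big)+O_\nu(|y'|^4).$$

Choose $z_0$ so that $h(z+z_0)<0$ near the maximizers of $h$, and then choose $\nu$ small. The second coefficient is then negative near every maximizer of the first. Let $\beta_0>0$ be the maximum of the first coefficient. For some $\nu'<\nu/2$ and $\gamma>0$ we obtain
$$\mathcal B_\infty[\chi_{\rm ring}]\le\beta_0-\gamma\qquad\text{for }\nu'\le|y'|\le2\nu'\text{ and all }z.$$
We now fix $s_0$ so that the error in (3.12) for $\chi_{\rm ring}$ is at most $\gamma/8$, and then fix $\delta$.

*The tube.* Let $\vartheta_1$ be the multiple of $\vartheta(\cdot/\nu')$ with integral one, and set
$$\chi_{\rm tube}=\frac{m}{\int_{\mathcal I}\omega}\,\vartheta_1(y')\,W\Lambda(z/W).$$
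Uniformly in $\zeta\in\mathbb R$ and $\epsilon>0$,
$$\int\frac{\Lambda'(\zeta-s)}{\sqrt{\epsilon^2+s^2}}\,ds=2\Lambda'(\zeta)\log\frac1\epsilon+\Lambda_1(\zeta)+O(\epsilon),$$
with $\Lambda_1$ bounded and continuous. With $\zeta=z/W$, the second formula for $\mathcal T_\sigma$ and (3.11) give
$$\mathcal B[\chi_{\rm tube}]=\beta_W(\zeta)I-2m\Lambda'(\zeta)\big(Q(y')-Q(0)\big)+O_m(1/W).$$
Here $\beta_W=2m\Lambda'\log W+O_m(1)$ and $Q=\nabla'[(y'\log|y'|)*\vartheta_1]$.

Let $l=\log|\cdot|*\vartheta_1$, which is radially nondecreasing, and let $\bar l$ be its average over the disc of radius $|y'|$. The eigenvalues of $Q$ are $\bar l+\frac12$ and $2l-\bar l+\frac12$. Therefore $Q(y')\ge Q(0)$ everywhere, and $Q(y')\ge Q(0)+c$ for $|y'|\ge\nu$.

*Assembly.* Let $\zeta_0$ maximize $\beta_W$. For large $W$ we have $\Lambda'(\zeta_0)\ge\frac34\max\Lambda'$. Translate the rings so that $\beta_0$ is attained at $y_-=(0,W\zeta_0)$. Put $\chi=\chi_{\rm ring}+\chi_{\rm tube}$ and $\beta_*=\beta_0+\beta_W(\zeta_0)$. Take $m$ large, and then $W$ large.

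Then $\mathcal B[\chi](y_-)\ge\beta_*-\gamma/4$, while $\mathcal B[\chi]\le\beta_*-3\gamma/4$ on the support:

- on the rings, because the $Q$ term is at most $-cm$;
- on the part of the tube where $\Lambda'\ge0$, by the margin $\gamma$;
- on the rest of the tube, because there $\mathcal B[\chi]\le C_m$, whereas $\beta_*\to\infty$ with $W$.

Let $y_+$ be an axis point at which $\Lambda'(z/W)$ is minimal, and take $\lambda=(\beta_*-\gamma/2)^{-1}$. ∎

### 3.4 Inserting the last body

Use this profile, with $\mu g(\tau)G(\tau)=8\pi\lambda$. By (3.7),
$$\int bG\le C,\qquad\int_{\mathcal I^c}bG\le Ce^{-cL},\qquad b\le e^{CL}/\Gamma\text{ on }\mathcal I,\qquad\int b\le Ce^{-cL}.\tag{3.13}$$
We repeat the fixed-point argument of Lemma 6, adding to the definition of $\mathcal U$ the convex constraint $\|\nabla U-\nabla U^0\|_\infty\le\Gamma^{-1/4}b$ on $\mathcal I$. Let $U\in\mathcal U$.

*Up to time $\tau+L$.* Apply Lemma 3 with $t_2=\tau+L$. For $s\le t\le t_2$ we have $\hat p(t)\ge\max(e^{-CL},e^{-3(t-s)}\hat p(s))$, so the corresponding $G_1(s)$ is at most $e^{CL}\hat p(s)^{7/4}$. By Step 1 and Lemma 4(b),
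$$\eta\le De^{CL}\int_{t_1}^{t_2}\mu g\,\hat p^{-1/8}\le De^{CL}/\Gamma.$$
The geometric estimates of Lemma 6 therefore hold up to $t_2$. On $\mathcal I$ we get $|Y-\hat Fy|\le De^{CL}/\Gamma$ for bounded $y$. By (2.2), the image of $U$ satisfies the added constraint.

*All times.* Fix $y$ in the support or on $\Sigma=[y_+,y_-]$. On $\mathcal I$, let $c_1(t),c_2(t)$ be the radial and azimuthal entries of $\nabla U^0(t,\hat Fy)$. Set them to zero elsewhere. Write the solution of $\ddot p_i+\dot p_i=(-a+c_i)p_i$ as $p_i=p\phi_i$. Then
$$\phi_i(t)=1+\int_{t_1}^tG(s)\Big(1-\frac{H(t)}{H(s)}\Big)c_i(s)\phi_i(s)\,ds.\tag{3.14}$$
By (3.9) and (3.11), $\int G|c_i|\le C$, so $\phi_i$ is bounded and has bounded variation. By (3.10), $\phi_i=1+o(1)$ up to time $\tau+L$, and afterwards
$$\phi_i(t)=1-\big(1-H(t)/H(\tau)\big)\lambda\mathcal B[\chi]_{ii}(y)+o(1).\tag{3.15}$$

If $y$ is in the support, Lemma 7 gives $c\le\phi_i\le C$. Apply Lemma 3 on $[t_1,\infty)$, with base solution $\operatorname{diag}(p_1,p_2,q)$, to two labels within distance $r_0$ of $y$. Its weights are comparable to $G,G,1$. The contributions to $\eta$ are at most:

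- $CDe^{-cL}$ from times outside $\mathcal I$;
- $Cr_0+o(1)$ from the horizontal block on $\mathcal I$, by (3.9);
- $De^{CL}\Gamma^{-1/2}$ from the other entries on $\mathcal I$.

Fix $r_0$ small. Then $\dot\xi=(M+E)\xi$ with $\int|E|\le C$, where $C$ is independent of $D$ for large $T$.

Cover the support by finitely many pieces of diameter $r_0$. On each piece the flow is injective, its Jacobian is comparable to $\hat p^2\hat q$, and $|Y'|\asymp\hat p$. As in Lemma 6, $g[\varrho]\le Cb$. For large $D$ the set $\mathcal U$ is invariant, and there is a fixed point.

For $y\in\Sigma$, the ratio $p^y/p$ solves (3.14) with the true horizontal entry of $\nabla U$ in place of $c_i$. The two coefficients differ by $o(1)$ in $L^1(G\,dt)$, so $p^y/p=\phi_1+o(1)$. Lemma 7 and (3.15) give the claims about $p^y$ in (M3). The claims about $a^y$ follow from Step 1, (3.5), (3.8) and (3.13).

Finally, for every body $\hat p/P$ and $\hat q$ lie in $[K^{-1},K]$. Thus (M1), (M2) and the bound on $|Y_J|$ along $\Sigma$ follow from (3.3), its analogue for the last body, (2.3), and $\sum\mathcal E\le T^{o(1)}$. This proves Proposition 5. ∎

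## 4. Adding a generation to an exact solution

Set
$$T_n=T_{n-1}\log^4T_{n-1},\qquad R_n=\exp(-T_{n-1}/\log T_{n-1}),\qquad\epsilon_n=C_0\sum_{m=0}^n\log^{-2}T_m,$$
where $C_0$ is a large absolute constant. For large $T_0$, every $\epsilon_n$ is at most $\delta/2$.

### 4.1 The induction hypothesis

Generation $m$ consists of an initial distribution $f_{0,m}$, divided into pieces, and a *reference motion* of its particles. A *pair* means two particles of the same piece with the same initial velocity. We write $\bar\xi$ for their reference separation.

Each generation will satisfy $|\bar\xi(t)|\ge R_m|\bar\xi(T_0)|$. In addition, any motion whose pairs obey $|\xi|\ge\frac14|\bar\xi|$ will have a density $\rho^{(m)}$ with
$$\|\rho^{(m)}\|_1\le R_m^{1.9},\qquad\|\rho^{(m)}\|_\infty\le R_m^{-1.1},\qquad\int g_0[\rho^{(m)}]\le CT_m^{1/200}.\tag{4.1}$$
These bounds imply the hypothesis of Lemma 2.

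**Hypothesis $(\mathrm H_n)$.** The solution $u^n$ with datum $\sum_{m\le n}f_{0,m}$ is global, and all its pairs satisfy $|\xi|\ge\frac14(1+2^{-n})|\bar\xi|$. It has an axial trajectory $X_n$ with initial velocity $v_*$ and $|X_n(T_0)|\le\sum_{m\le n}R_m^{1/2}$. The strain along $X_n$ is admissible, and
$$\int a_-+\int_{T_{n+1}/8}^\infty|a|\le\epsilon_n .$$
If $n\ge1$, then $X_n$ is at distance at least $R_n^2$ from all particles for $t\ge T_n/4$, and
$$p\ge R_n\text{ on }[T_0,T_n],\qquad p(\infty)=R_{n+1}^{0.51}.$$

Lemma 2 with $f=0$ gives $(\mathrm H_0)$. Assume $(\mathrm H_{n-1})$ and write
$$T=T_n,\quad T_-=T_{n-1},\quad R=R_n,\quad\bar u=u^{n-1},\quad X_*=X_{n-1}.$$
Let $a_0$ be the strain along $X_*$, let $ge_3$ be its slip, and let $\kappa=p_0(\infty)$. Lemma 2 and (4.1) give the assumption on $g$ and (3.1).

Put $P_1=\exp(T^{1/4})$. If $n=1$, let $t_1=T_0$; in this case $P\asymp1$. If $n\ge2$, let $t_1$ be the first time at which $P=P_1$. Then $T_-<t_1\le T/4$, and $P\ge R^{-1/2}$ up to time $T_-$.

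Apply Proposition 5, and give body $j$ the length scale
$$\theta_j=R\theta^{j-1},\qquad\theta=P_1^{-2}.$$
The numbers $K$, $P_1$, $\theta^{-J}$ and $R_{n-1}^{-1}$ are all at most $R^{-o(1)}$. By Lemma 2(b),(c),
$$\int\|\nabla\bar u\|_{C^{0.9}}\le R^{-o(1)},\qquad\int_{T_-/2}^\infty\|\nabla\bar u\|_{C^{1,1/2}(B_{R^{0.4}}(X_*))}\le R^{-o(1)}.\tag{4.2}$$
The second bound is used only for $n\ge2$.

### 4.2 Pulling the bodies back through the previous lens

**Lemma 8.** *Let $n\ge2$, $|x_1|\le KP_1R$ and $|v-v_*|\le R^{0.005}$. There is a trajectory $X_*+\zeta$ of $\bar u$ with initial velocity $v$ and $\zeta(t_1)=x_1$. It depends on $(x_1,v)$ in a $C^1$ and symmetric way, and for $t\le t_1$,*
$$|\zeta(t)|\le C\frac{P(t)}{P_1}|x_1|+R^{-o(1)}|v-v_*|e^{-(t-T_0)/2},\qquad|\dot\zeta-M_0\zeta|(t_1)\le R^{1.002}.\tag{4.3}$$
*Two such trajectories with the same $v$ satisfy $\dot\xi=(M_0+E)\xi$, with $\int|E|+|E(t_1)|\le R^{0.003}$.*

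*Proof.* Define convex sets
$$\Omega(t)=\begin{cases}\{|x|\le R^{0.004}\},&t<T_-/2,\\ \{|x|\le R^{0.48},\ |x_3|\le R^{0.9}\},&T_-/2\le t\le t_1.\end{cases}$$
Let $B$ be any average of $\nabla\bar u$ over $X_*+\Omega$, extended by $A_0$ after $t_1$. We estimate $\eta$ in Lemma 3 on $[T_0,\infty)$.

By $(\mathrm H_{n-1})$, $p_0(s)^{-2}\le R^{-o(1)}e^{(s-T_0)/2}$, and $G\le R^{-o(1)}$ before $T_-/2$. By (4.2), times before $T_-/2$ contribute at most $R^{0.0036-o(1)}$.

At later times $G\le C/\kappa=CR^{-0.51}$, by Lemma 4(a). The horizontal block of $\nabla\bar u$ is even in $x'$, so its deviation from that of $A_0$ is of order $|x_3|+|x'|^{3/2}$. It contributes at most $R^{0.72-0.51-o(1)}$. The other entries contribute at most $R^{0.48-0.255-o(1)}$. This proves the last assertion for trajectories that stay in $X_*+\Omega$.

Compare such a trajectory with $X_*$. In Lemma 3 we have $|\psi|\le C|v-v_*|e^{T_0-t}/p_0$. Backward integration gives
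$$\frac{|\zeta(t)|}{p_0(t)}\le C\frac{|x_1|}{p_0(t_1)}+C\int_t^{t_1}\frac{|\psi|}{p_0},$$
and (4.3) follows. Its first term is at most $R^{0.49-o(1)}$.

Next, $\psi_3:=\dot\zeta_3-\ell_q\zeta_3$ satisfies
$$\dot\psi_3+(1+\ell_q)\psi_3=O\big(\|\nabla\bar u\|_{C^{0.9}}|\zeta|^{1.9}\big).$$
So $\int_{T_-/2}^{t_1}|\psi_3|\le R^{0.93-o(1)}$, and $|\zeta_3|\le R^{0.92}$ on $[T_-/2,t_1]$.

These bounds place $\zeta$ strictly inside $\Omega$. For fixed $v$, the map $\zeta(T_0)\mapsto\zeta(t_1)$ is injective on such trajectories and has invertible derivative. The implicit function theorem and continuation from $(x_1,v)=(0,v_*)$ finish the proof. ∎

Let $\phi$ be a smooth symmetric probability density supported in $|v-v_*|\le R^{0.005}$, with $\phi\le CR^{-0.015}$. The new particles have labels $(j,y,v)$ and mass element $\theta_j^2\mu_j\chi_j(y)\phi(v)\,dy\,dv$.

Their reference position is $X_*+\bar\zeta$. For $t\ge t_1$ we set $\bar\zeta=\theta_jY_j(t,y)$. Before $t_1$, $\bar\zeta$ is the trajectory of Lemma 8 ending at $\theta_jY_j(t_1,y)$. Its initial point defines $f_{0,n}\in C_c$, supported in $\mathcal D$.

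The Jacobian from $T_0$ to $t_1$ is at most $K\kappa^2P_1^2$. By (M1),
$$\|f_{0,n}\|_\infty\le R^{-0.015}\,R^{-1-o(1)}\,R^{1.02}\le R_n^{0.004}\qquad(n\ge2).\tag{4.4}$$
For $n=1$, take $\phi$ supported in $|v-v_*|\le R^2$ and start the particles at their reference positions.

In both cases we add to body $J$ massless *tracers* with labels $y\in\Sigma$ and $v=v_*$. On the axis $E$ is diagonal, so tracers satisfy $|\bar\zeta|\le R^{1-o(1)}$ at all times.

By (M2) and Lemma 8, the pairs of body $j$ satisfy, at all times,
$$K^{-1}\theta_j|y-\tilde y|\le|\bar\xi|\le KP\theta_j|y-\tilde y|.\tag{4.5}$$
For each fixed $v$, the reference density of body $j$ is at most $K\theta_j^{-1}P^{-2}$.

Suppose a motion has $|\xi|\ge\frac14|\bar\xi|$. Particles of one piece and one $v$ that lie in a ball of radius $s$ then have reference positions in a ball of radius $8s$. So the density $\rho_j$ of body $j$ satisfies
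$$\|\rho_j\|_\infty\le K\theta_j^{-1}P^{-2},\qquad[\rho_j]\le KP^{-4/3},\qquad[\rho_j]\le C[\varrho_j]\ \text{ for }t\ge t_1.\tag{4.6}$$
Thus generation $n$ has the properties required in Section 4.1.

### 4.3 The exact solution follows the reference motion

Let $u$ be the solution with generation $n$ added. Let $\tilde X_*$ be its trajectory with the same initial data as $X_*$. For particles and tracers of body $j$ define
$$\tilde Y=(X-\tilde X_*)/\theta_j,\qquad d_j(t)=\sup_{t_1\le s\le t}\ \sup_{y,v}|\tilde Y-Y_j|(s).$$
Write $\xi^{\rm old}$ for the separation of an old pair in the flow $\bar u$. We work on the maximal interval on which
$$|\xi-\xi^{\rm old}|\le R^{1/8}|\xi^{\rm old}|\ \text{(old pairs)},\qquad|\xi-\bar\xi|\le\tfrac12|\bar\xi|\ \text{(new pairs)},\qquad d_j\le P_1^{-1/6}.\tag{4.7}$$
There (4.1), (4.6) and Lemma 2 apply, and $\int\|\nabla u\|_\infty\le T^{1/100}$. The factor in (2.3) is therefore at most $K$. We shall strictly improve (4.7), which proves that the solution is global.

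**Step A: reaction of the old solution.** Write $u=\bar u+u^{\rm new}+u^{\rm rem}$, where $u^{\rm new}=\sum_j\mathcal L\mathcal F_j$ is generated by the drag of the new bodies. Then
$$u^{\rm rem}=\mathcal L(\mathcal F^{\rm old}-\bar{\mathcal F})-\mathcal L\operatorname{div}(u\otimes u-\bar u\otimes\bar u).$$
Here $\mathcal F^{\rm old},\rho^{\rm old}$ refer to the old particles in the flow $u$, and $\bar{\mathcal F},\bar\rho$ to the same particles in the flow $\bar u$.

Let $h(t)=\sup|u(t,X^u)-\bar u(t,X^{\bar u})|$, the supremum being over trajectories with common initial data. Put $\mathcal H(t)=\int_{T_0}^t(h+\|u-\bar u\|_\infty)$. Positions and velocities in the two flows differ by at most $\mathcal H$. The slips differ by at most a function whose time integral is bounded by $2\mathcal H$. Also $h\le\|u-\bar u\|_\infty+\|\nabla\bar u\|_\infty\mathcal H$.

Write the forces as integrals over initial data and use (2.1). Treat the quadratic term as in Lemma 2(b). We obtain
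$$\int_{T_0}^t\|u^{\rm rem}\|_\infty\le CT_0^{-1/2}\mathcal H(t)+C\int_{T_0}^tg_0([\rho^{\rm old}]+[\bar\rho])\,\mathcal H .$$
Gronwall's inequality, (2.1) and (4.6) give
$$\mathcal H(t)\le K\int_{T_0}^t\|u^{\rm new}\|_\infty\le KR\,P(t)^{-2/3}.\tag{4.8}$$

To estimate $\nabla u^{\rm rem}$, split at time lag $R^2$. For smaller lags, bound the contributions of the two solutions separately, using $\|\nabla\mathcal O(s)\|_1\le Cs^{-1/2}$. For larger lags, take differences as above and use $\|\nabla^2\mathcal O(s)\|_1\le C/s$, or the $L^2$ kernel bounds when $s\ge1$. The old densities are at most $R^{-o(1)}$, so
$$\int\|\nabla u^{\rm rem}\|_\infty\le R^{1-o(1)}.\tag{4.9}$$

**Step B: times before $t_1$, for $n\ge2$.** Consider two trajectories in the flow $u$, and the two with the same initial data in the flow $\bar u$. Their matrices satisfy
$$|B-\bar B|\le\|\nabla(u-\bar u)\|_\infty+\|\nabla\bar u\|_{C^{0.9}}\mathcal H^{0.9}.$$
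Recall that $P$ is almost decreasing and $P\le2R^{-0.51}$. By (2.1), (4.2), (4.6), (4.8) and (4.9),
$$\int_{T_0}^{t_1}|B-\bar B|\,P\le KP_1^{-1/3}.\tag{4.10}$$

At time $T_-/2$, (4.8) bounds the errors in position and velocity by $KR^{4/3}$. Afterwards $|\bar\zeta|\le KP\theta_j$. Apply (2.3) and (4.10) to a particle paired with $X_*$, and include the velocity jump in (4.3). This gives
$$|\tilde Y-Y_j|(t_1)+|\dot{\tilde Y}-\dot Y_j|(t_1)\le P_1^{-1/4}.\tag{4.11}$$
For $n=1$, (4.11) holds by construction.

**Step C: the new field is quasi-steady.** Let $\tilde\varrho_i$ be the image of $\mu_i\chi_i\phi\,dy\,dv$ under $\tilde Y$, and let $\tilde U_i=g\,\Phi*\tilde\varrho_i$. We claim that, for $t\ge t_1$ and $|x|\le R^{0.9}$,
$$\nabla u(t,\tilde X_*+x)=A_0+\sum_i\nabla\tilde U_i(x/\theta_i)+O(\mathsf e(t)),\qquad\int\mathsf e\le R^{1/4}.\tag{4.12}$$
By (4.2), (4.8) and (4.9), it suffices to compare $\nabla\mathcal L\mathcal F_i$ with
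$$g\,\nabla\Phi*\rho_i=\int_0^\infty\nabla\mathcal O(s)*(g\rho_ie_3)(t)\,ds .$$
The mass of $\rho_i$ is at most $R^{2-o(1)}$ and its density is at most $R^{-1-o(1)}$. We measure errors in $L^1_tL^\infty_x$.

- Lags $s\ge R^{3/2}$ contribute at most $R^{1/2-o(1)}$ to either expression, since $|\nabla\mathcal O(s)|\le Cs^{-2}$.
- For smaller lags, replace the slip at time $t-s$ by $g(t)e_3$. New particles stay within $R^{0.47}$ of $X_*$ after time $T_-/2$. So, from time $t_1-1$ on, their slips differ from $ge_3$ by at most $R^{0.45}$ in $L^1_t$. Also $|g(t)-g(t-s)|\le Ct^{-2}R^{0.3}$ by Lemma 2(a). The total error is at most $R^{0.3-o(1)}$.
- Finally replace $X(t-s)$ by $X(t)$. The displacement is at most $s$ and $\|\nabla^2\mathcal O(s)\|_1\le C/s$, so the error is at most $R^{3/2}R^{-1-o(1)}$.

When $n=1$, the initial interval of length $R^{3/2}$ contributes at most $R^{3/2-o(1)}$. This proves (4.12).

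**Step D: positions after $t_1$.** Integrating (4.12) along a segment gives, for body $j$,
$$\ddot{\tilde Y}+\dot{\tilde Y}=A_0\tilde Y+\sum_i\frac{\theta_i}{\theta_j}\Big[\tilde U_i\Big(\frac{\theta_j}{\theta_i}\tilde Y\Big)-\tilde U_i(0)\Big]+O(KP_1\mathsf e).$$

- For $i>j$, the term is $O(Kg\theta)$.
- For $i<j$, the rescaled body $i$ is at distance at least $1/K$ from the origin, and $[\varrho_i]\le KP^{-4/3}$. The term is therefore $\nabla U_i(0)\tilde Y+O(Kg(d_i+\theta P_1))$.
- For $i=j$, (2.2) gives $\|\tilde U_j-U_j\|_\infty\le Cg[\varrho_j]d_j$.

Compare with (3.2), using (M1), (4.11) and Gronwall's inequality. We get $d_j\le K(P_1^{-1/4}+\sum_{i<j}d_i)$. Since $J\le T^{1/9}$,
$$d_j\le(2K)^JP_1^{-1/4}\le P_1^{-1/5}.\tag{4.13}$$

**Step E: new pairs.** Let $B$ and $\bar B$ be the matrices of a pair in the exact and reference motions. By (2.3), (4.5) and Lemma 8,
$$|\xi-\bar\xi|(t)\le K\Big(R^{0.002}+\int_{T_0}^t|B-\bar B|P\Big)|\bar\xi(t)|.$$
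Up to $t_1$, use (4.10). After $t_1$, pairs with $|y-\tilde y|\ge P_1^{-1/10}$ are controlled directly by (4.13). For the remaining pairs there are two cases.

- When $P\ge P_1^{1/100}$, both matrices equal $A_0+O(\mathsf e+KgP^{-4/3})$.
- When $P\le P_1^{1/100}$, the rescaled segments have length at most $KP_1^{-0.09}$ and stay at distance at least $1/K$ from the origin. In (4.12) the terms with $i>j$ are $O(Kg\theta^2)$. The terms with $i<j$ are estimated as in Step D. The term $i=j$ has error at most $Kg\,d_j^{1/2}$, by (2.2).

Altogether
$$\int|B-\bar B|\,P\le KP_1^{-1/300}.\tag{4.14}$$
This improves the second bound in (4.7).

**Step F: old pairs.** We have $R^{o(1)}|\xi(T_0)|\le|\xi^{\rm old}|\le K|\xi(T_0)|$. If $|\xi(T_0)|\ge R^{1/2}$, then (4.8) suffices.

Otherwise the segment joining the pair has length at most $KR^{1/2}$. Before $T_-$, (4.6) gives $\int\|\nabla u^{\rm new}\|_\infty\le KR^{2/3}$. After $T_-$, the segment is at parabolic distance at least $cR_{n-1}^2$ from the new particles, so $\int|\nabla u^{\rm new}|\le R^{2-o(1)}$ along it. Now use (2.3), (4.2) and (4.9).

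In both cases $|\xi-\xi^{\rm old}|\le R^{1/4}|\xi^{\rm old}|$.

All three bounds in (4.7) have been improved. The solution $u^n=u$ is therefore global. It satisfies the pair condition in $(\mathrm H_n)$, since $R_n^{1/8}\le2^{-n-2}$.

### 4.4 The next focal point

The argument for (4.14) also applies to tracers. No separation from the origin is needed, because there are no bodies with $i>J$. Before $t_1$ we also use $|\bar\zeta|\le R^{1-o(1)}$ and (4.2). Thus the exact strain $a$ along tracer $y$ satisfies
$$\int|a-a^y|P\le KP_1^{-1/300}.$$
Since $|p^y|\le K\kappa P$, (2.3) gives $\|p-p^y\|_\infty\le K\kappa P_1^{-1/300}$.

By (M3), every tracer has $p\ge R_n$ on $[T_0,T_n]$. At one end of $\Sigma$, $p\ge R_n$ at all times. At the other end, $p(\infty)<0$. The function $p$ depends continuously on $y$ in the uniform norm.

Starting from the first end, let $X_n$ be the first tracer for which $p(\infty)=R_{n+1}^{0.51}$. Up to that tracer $p$ remains positive at all finite times. Indeed, a nonnegative solution with a zero has a double zero and so vanishes identically.

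The strain bound in $(\mathrm H_n)$ follows from (M3). For $t\ge T_n/4$, (M2) and (4.13) keep $X_n$ at distance at least $\theta_J/K\ge R_n^2$ from the new particles. It stays within $R_n^{0.9}$ of $X_{n-1}$ at all times, so it also avoids the old particles. This proves $(\mathrm H_n)$.

## 5. Proof of Theorem 1

By (4.4), $f_0=\sum_nf_{0,n}$ converges uniformly. It is continuous, nonnegative and supported in $\mathcal D$. Take $u_0=w(T_0)$. This is the Leray projection of a Gaussian of unit mass, so its $\dot B^{-3/2}_{2,\infty}$ norm is bounded and its $H^1$ norm is $O(T_0^{-3/4})$. The smallness conditions hold for large $T_0$.

By (4.8), $u^n$ converges to a field $u$, the trajectories converge uniformly, and
$$\int_{T_0}^\infty\|u-u^n\|_\infty+\sup|X^u-X^{u^n}|\le R_{n+1}^{0.9}.\tag{5.1}$$
On bounded time intervals the forces are uniformly bounded with uniformly compact support, so $u^n$ is bounded there in $C^{1,0.9}$. The limit is a global strong solution. The bounds of Lemma 2(a) pass to the limit and give part 1.

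For $t\ge T_n$, the first body of generation $n$ has mass at least $R_n^{2+o(1)}$. By (M2), (4.13) and (5.1), it lies in a ball of radius $R_n^{1-o(1)}$. Hölder's inequality gives
$$\|\rho(t)\|_{L^k}\ge R_n^{-1+3/k+o(1)}.$$
If $T_n\le t\le T_{n+1}$, then $\log(1/R_n)\ge t/\log^9t$. This proves the growth rate.

The speeds are $O(t^{-3/2})$, so all trajectories converge as $t\to\infty$. By (4.1), $\rho(t)$ is bounded in $L^2$, and hence converges weakly in $L^2$. The limit inherits the concentration above for every $n$, so it lies in no $L^k$ with $k>3$. This proves part 2.

Finally, (M3) and Section 4.4 give
$$\int_{T_n}^{T_n+s_0}\partial_3u^n_3(t,X_n)\,dt\ge\frac34 .$$
Replace the derivative by a difference quotient with step $R_{n+1}^{1/2}$, and then replace $u^n$ by $u$. By (4.2) at the next stage and (5.1), both errors tend to zero. Thus $\int_{T_n}^{T_n+s_0}\|\nabla u\|_\infty\ge\frac12$ for large $n$, which is part 3. Translating time by $T_0$ completes the proof. ∎
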